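\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}

\newcommand\cu{\underline{C}}
\newcommand\au{\underline{A}}
\newcommand\hrt{{\underline{Ht}}}
\newcommand\hw{{\underline{Hw}}}
\newcommand\dmc{DM_c}
\newcommand\wchow{{w_{Chow}}}
\newcommand\one{\mathbf{1}}
\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\re{\mathbb{R}}
\newcommand\ql{\mathbb{Q}_l}
\newcommand\qlb{\overline{\mathbb{Q}}_l}
\newcommand\p{\mathbb{P}}
\newcommand\af{\mathbb{A}}
\DeclareMathOperator\spe{Spec}
\DeclareMathOperator\ke{Ker}
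\DeclareMathOperator\en{End}
\DeclareMathOperator\cha{char}

\begin{document}

\title{The motivic $t$-structure is transversal to the Chow weight structure: over fields and in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that Voevodsky's motives over algebraically closed fields carry the motivic $t$-structure. We prove that this alone implies Beilinson's conjectures on weights for mixed motivic sheaves over every scheme $S$ that is separated and of finite type over a field or over an excellent Dedekind scheme (for example, over $\z$ or $\z_p$). Precisely, the motivic $t$-structure over $S$ is {\it transversal} to the Chow weight structure. Hence its heart has a weight filtration with semisimple factors, and the decomposition theorem holds for $S$-motives. This implication was known in characteristic $0$. In characteristic $p$ semisimplicity had to be assumed separately, and the case of mixed characteristic was open even under that assumption.

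The proof passes through all of Grothendieck's standard conjectures (including the one of Hodge type) and the weight-monodromy conjecture, which are deduced from the same hypothesis. We do not prove that the motivic $t$-structure exists.
\end{abstract}

\tableofcontents

\section*{Introduction}

Beilinson's conjectures (\cite{beilh}, \S5.10) attach to a base scheme $S$ an abelian category of mixed motivic sheaves, whose objects have weight filtrations with semisimple factors. In terms of the triangulated category $\dmc(S)$ of constructible motives with rational coefficients, this prediction has two parts. The first is that $\dmc(S)$ carries a {\it motivic} $t$-structure, lifting the perverse $t$-structure for $l$-adic sheaves. The second was put in a precise form by Bondarko in \cite{btrans}: this $t$-structure should be {\it transversal} to the Chow weight structure $\wchow$, which exists unconditionally. The purpose of this paper is to show that the second part follows from the first.

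\begin{main}
Assume that for every algebraically closed field $k$ the motivic $t$-structure exists on $\dmc(k)$, for some prime $l\neq\cha k$. Let $S$ be separated and of finite type over a field or over an excellent Dedekind scheme. Then the motivic $t$-structure on $\dmc(S)$ is transversal to $\wchow$.
\end{main}

Under this assumption, therefore, $f_*\one_X$ is a direct sum of shifts of simple motivic sheaves for any proper $f:X\to S$ with regular $X$. Also, the Chow-weight spectral sequences for perverse \'etale homology over $S$ degenerate at $E_2$, as conjectured in \cite{bmm}.

The closest earlier results are the following. Beilinson \cite{beilr} deduced from the motivic $t$-structure over a field the standard conjectures of Lefschetz and K\"unneth type. In characteristic $0$ he also deduced the semisimplicity of pure motives, by means of Hodge theory. Bondarko \cite{bmm} proved that the motivic $t$-structure exists over $S$ if it exists over algebraically closed fields. He also proved that transversality passes from fields to varieties over them. Together these papers give the Main Theorem for varieties in characteristic $0$. In characteristic $p$ transversality over fields remained an additional assumption, and for mixed characteristic $S$ no weights were obtained.

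Our proof has four steps.

First, we show that semisimplicity is a formal consequence of the tensor structure. Remark 1.2.5(1) of \cite{btrans} points out that transversality is in general stronger than the condition that $t$-truncations preserve the heart of the weight structure. We prove that the two conditions are equivalent if the heart of $t$ is Tannakian. This settles the case of a field, and shows that homological equivalence coincides with numerical equivalence. The argument uses a Koszul complex and Jannsen's trace argument \cite{jan}. A related implication for abelian varieties over finite fields, with conservativity as the hypothesis, is due to Ancona \cite{anccons}.

Second, we need positivity. We show that the hard Lefschetz theorem alone forces the non-strict Hodge index inequality for primitive algebraic classes. With the first step this gives the standard conjecture of Hodge type. In characteristic $p$ that conjecture is known for surfaces and in some special cases; these include abelian fourfolds \cite{ancfour} and, by \cite{milpol} and \cite{oai}, all abelian varieties (see \cite{milrep}). The idea of applying hard Lefschetz to a projective bundle goes back to Bloch and Gieseker \cite{bg}.

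Third, positivity yields the weight-monodromy and the local invariant cycle statements for semistable schemes. This step follows the argument of Deligne and M. Saito in the form given in \cite{gn}. Its relation to the standard conjectures is well known (see \cite{msai} and \cite{ito}); we include a proof of the version that we need. For unconditional cases of the weight-monodromy conjecture in mixed characteristic see \cite{rz}, \cite{ito}, and \cite{scho}.

Fourth, we pass from a discrete valuation ring to schemes over it. Gabber's purity theorem (\cite{bbd}, \S5.3) is not available in mixed characteristic. Instead we use an exact integral transform that moves a constituent of the wrong weight to a point of codimension one. It is a variant, with a Kummer kernel, of Brylinski's Radon transform \cite{bry}.

The results of \S\S1--2 are unconditional. The Main Theorem is an implication between conjectures, and the existence of the motivic $t$-structure remains open.

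{\bf On signs of weights.} We follow \cite{btrans}: $\cu^{w\le i}=\cu^{w\le 0}[i]$, $\cu^{w\ge i}=\cu^{w\ge 0}[i]$, and there are no non-zero morphisms from $\cu^{w\le 0}$ to $\cu^{w\ge 1}$.

The paper is arranged as follows. In \S\ref{sgen} we give two criteria for transversality. In \S\ref{spos} we prove the index inequality; no motives appear there. In \S\ref{sfield} we treat motives over fields and over discrete valuation rings. In \S\ref{sbase} we construct the transform and prove the Main Theorem.

\begin{notat}
$\cu$ is a triangulated category with a bounded $t$-structure $t$ and a bounded weight structure $w$ (see \cite{bws}). Their hearts are $\hrt$ and $\hw$, and $H^a:\cu\to\hrt$ is the $a$-th cohomology functor for $t$. Objects of $\cu^{w=i}=\hw[i]$ are called {\it pure of weight $i$}. An object {\it lies in degree $c$} if it belongs to $\hrt[-c]$. We write $D\perp E$ if all morphisms from objects of $D$ to objects of $E$ vanish.

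For a variety $X$ over an algebraically closed field, $H^*(X)$ is its \'etale cohomology with coefficients in $\qlb$, with Tate twists trivialized. If $X$ is smooth projective, $A^j(X)\subset H^{2j}(X)$ is the $\q$-span of the classes of codimension $j$ cycles. An {\it ample class} is the class of an ample $\q$-divisor.

A scheme is called {\it reasonable} if it is separated and of finite type over a field or over an excellent (separated, connected) Dedekind scheme.
\end{notat}

\section{Criteria for transversality: the general case}\label{sgen}

In \S\ref{srem} we put some results of \cite{btrans} in a convenient form. In \S\ref{stann} we treat tensor triangulated categories.

\subsection{Reminder}\label{srem}

Recall that $t$ is {\it transversal} to $w$ if for all $M\in\hrt$ and $i\in\z$ there is a subobject $M'\subset M$ with $M'\in\cu^{w\le i}$ and $M/M'\in\cu^{w\ge i+1}$. This is one of the equivalent conditions of Theorem 1.2.1 of \cite{btrans}. By that theorem, objects of $\hrt$ then have functorial weight filtrations, whose factors belong to the abelian semisimple categories $\hrt\cap\cu^{w=i}$.

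\begin{pr}\label{pcrit}
I Let $\au_i\subset\hrt\cap\cu^{w=i}$, $i\in\z$, be full additive subcategories that are abelian semisimple and generate $\cu$ as a triangulated category. Suppose that $\au_i\perp\au_j$ for $i>j$. Then $t$ is transversal to $w$, and every object of $\hw$ is a finite direct sum of objects of the categories $\au_i[-i]$.

II Suppose that all objects of $\hrt$ have finite length.

1. $t$ is transversal to $w$ if and only if every simple object of $\hrt$ is pure.

2. In this case every object of $\hw$ is a direct sum of shifts of simple objects of $\hrt$. An object $M$ belongs to $\cu^{w\le 0}$ if and only if, for all $a$, the simple subquotients of $H^a(M)$ have weights at most $a$.
\end{pr}
\begin{proof}
I The orthogonality axioms for $t$ and $w$ give $\au_i\perp\au_j[s]$ for $s<0$ and for $s>i-j$. Hence the $\au_i$ satisfy condition (i) of Theorem 1.2.1 of \cite{btrans}. That theorem yields transversal bounded structures $t'$ and $w'$. The heart of $t'$ is the extension closure of the $\au_i$, and the heart of $w'$ consists of the sums of objects of the $\au_i[-i]$ (Remark 1.2.3(2) of ibid.). These hearts are contained in $\hrt$ and $\hw$ respectively. Since all four structures are bounded, $t'=t$ and $w'=w$.

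II If $t$ is transversal to $w$, the weight filtration of a simple object has a single non-zero factor, so this object is pure. Conversely, if the simple objects are pure, apply assertion I to the categories of finite sums of simple objects of weight $i$. This also gives the first part of assertion 2. The second part is Proposition 1.2.4(I) of \cite{btrans}, as restated in Remark 1.2.5(2) of ibid.
\end{proof}

\subsection{The case of a Tannakian heart}\label{stann}

\begin{theo}\label{ttann}
Let $\cu$ be a $\q$-linear rigid tensor triangulated category. Suppose that both $\hw$ and $\hrt$ contain the unit $\one$ and are stable under tensor products and duals, and that $\hrt$ is Tannakian over $\q$ for the induced tensor structure. Suppose also that $H^a(M)$ is pure of weight $a$ for all $M\in\hw$ and $a\in\z$.

1. If $U\in\hrt$ is pure, then any non-zero morphism $f:\one\to U$ is a split monomorphism.

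2. $t$ is transversal to $w$.
\end{theo}
\begin{proof}
1. Let $m$ be the weight of $U$. Since $f\neq 0$, we have $m\le 0$. For $n=\dim U$ consider the Koszul complex given by the exterior product with $f$:
$$0\to\one\to U\to\Lambda^2U\to\dots\to\Lambda^nU\to 0.$$
It is exact in $\hrt$, since a fibre functor sends it to the Koszul complex of a non-zero vector. Each $\Lambda^aU$ is a retract of $U^{\otimes a}$, and so belongs to $\cu^{w\le 0}$.

Let $K_a$ be the kernel of $\Lambda^aU\to\Lambda^{a+1}U$. Then $K_{n+1}=0$, and we have distinguished triangles $K_{a+1}[-1]\to K_a\to\Lambda^aU$. By descending induction all $K_a$ belong to $\cu^{w\le 0}$. Hence $K_2\perp\one[1]$, and the exact sequence $0\to\one\to U\to K_2\to 0$ splits.

2. Put $\au_i=\hrt\cap\cu^{w=i}$. These categories generate $\cu$, since $\hw$ does and the cohomology of objects of $\hw$ is pure.

Let $g:V\to V'$ be a non-zero morphism with $V\in\au_i$ and $V'\in\au_j$. By assertion 1 the corresponding morphism $\one\to V^\vee\otimes V'$ splits. So $\one$ is pure of weight $j-i$, whence $i=j$. Moreover, a retraction corresponds to a morphism $g':V'\to V$ with $\operatorname{tr}(g'g)=1$.

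Now take $V'=V$. Nilpotent endomorphisms in $\hrt$ have trace zero. Hence no $g\neq0$ lies in the radical of the finite-dimensional algebra $\en(V)$, and this algebra is semisimple. Since $\au_i$ is idempotent complete, it is abelian semisimple (\cite{jan}, Lemma 2). It remains to apply Proposition \ref{pcrit}(I).
\end{proof}

\begin{rema}
A super-Tannakian heart is not sufficient. Let $\au$ be the abelian tensor category of bounded complexes of finite-dimensional $\q$-vector spaces, and $\cu=D^b(\au)$. Acyclic complexes are projective and injective in $\au$, and $\one$ has no higher self-extensions. Since these objects generate $\cu$, their finite sums form the heart of a weight structure (\cite{bws}, Theorem 4.3.2(II)). All the other assumptions of the theorem hold. Yet the embedding of $\one$ into an acyclic complex does not split.
\end{rema}

\section{Positivity from the hard Lefschetz theorem}\label{spos}

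In this section all varieties are smooth and projective over an algebraically closed field of arbitrary characteristic. We use the weak Lefschetz theorem and Deligne's hard Lefschetz theorem (\cite{weil2}, Th\'eor\`eme 4.1.1). In \S\ref{seig} we show that the ratio of two ample classes cannot act on a primitive class by an imaginary quadratic irrationality. In \S\ref{sind} we produce such an irrationality from a cycle whose self-intersection has the wrong sign.

\subsection{On ratios of ample classes}\label{seig}

Let $T'\subset T$ be a smooth complete intersection of ample divisors. By weak Lefschetz and duality, the restriction $H^i(T)\to H^i(T')$ is bijective for $i<\dim T'$, and the Gysin map is bijective on $H^i(T')$ for $i>\dim T'$. The following consequence is well known.

\begin{lem}\label{lmix}
Let $T$ be connected of dimension $D$, and let $L_1,\dots,L_c$ be ample classes, $1\le c\le D$. Then multiplication by $L_1\cdots L_c$ is injective on $H^{D-c}(T)$.
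\end{lem}
\begin{proof}
Cut $T$ by general divisors whose classes are multiples of $L_1,\dots,L_{c-1}$. We obtain a smooth $T'$ of dimension $D-c+1$. Up to a non-zero scalar, our map is the composition of the restriction to $T'$, the hard Lefschetz isomorphism for $L_c$ on $T'$, and the Gysin map.
\end{proof}

\begin{lem}\label{leig}
Let $Y$ be connected of odd dimension $D$, and let $A,B$ be ample classes on it. Let $x$ belong to an imaginary quadratic subfield $F\subset\qlb$. Suppose that some non-zero $u\in H^{D-1}(Y)$ satisfies
$$A^2u=0,\qquad Bu=xAu.$$
Then $x\in\q$.
\end{lem}
\begin{proof}
Assume that $x\notin\q$, and identify $F\otimes\re$ with $\mathbb{C}$. Since $x$ is not real, for some $k$ the origin is an interior point of the convex hull of $1,x,\dots,x^{k-1}$.

Denote by $A_j,B_j$ the pull-backs of $A,B$ from the $j$-th factor of $Y^k$. For positive rational $\eta,\alpha_1,\dots,\alpha_k$ consider the ample classes
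$$L_i=B_i+A_{i+1}+\eta\sum_{j\neq i,i+1}A_j\quad(1\le i<k),\qquad L_k=\sum_j\alpha_jA_j.$$
We have $A^2u=ABu=B^2u=0$. So, when $L_1\cdots L_k\cdot u^{\boxtimes k}$ is expanded, only the terms having exactly one divisor on each factor survive. Thus
$$L_1\cdots L_k\cdot u^{\boxtimes k}=\Big(\sum_j\alpha_jp_j\Big)(Au)^{\boxtimes k}.$$
Here $p_j\in F$ is defined as follows. Take the $(k-1)\times k$ matrix with entries $x$ at $(i,i)$, $1$ at $(i,i+1)$, and $\eta$ elsewhere; delete its $j$-th column; take the permanent.

For $\eta=0$ we would have $p_j=x^{j-1}$. So for a small $\eta>0$ the origin is interior to the convex hull of the $p_j$. Then $\sum\alpha_jp_j=0$ has a solution with all $\alpha_j>0$. This equation is a pair of linear equations over $\q$, so the $\alpha_j$ can be chosen rational. This contradicts Lemma \ref{lmix}, since $u^{\boxtimes k}$ is a non-zero element of $H^{kD-k}(Y^k)$.
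\end{proof}

\subsection{The index inequality}\label{sind}

\begin{theo}\label{tind}
Let $X$ be connected of dimension $2m>0$, let $L$ be an ample class, and let $z\in A^m(X)$ satisfy $Lz=0$. Then $(-1)^m\int_Xz^2\ge 0$.
\end{theo}
\begin{proof}
Assume that $(-1)^m\int_X z^2<0$. We construct a counterexample to Lemma \ref{leig}. In this proof the degree of a class means half of its cohomological degree.

{\bf A projective bundle.} Let $h$ be the class of a point on $\p^1$. Some non-zero multiple of $zh$ is the Chern character of an element of $K_0(X\times\p^1)$. On a projective variety every element of $K_0$ is the difference of a vector bundle and a trivial one. Indeed, any bundle is a quotient of a sum of copies of some $\mathcal{O}(-n)$, $n>0$, and $\mathcal{O}(-n)$ is a subbundle of a trivial bundle. Since $h^2=0$, we obtain a bundle $\mathcal{E}$ on $X\times\p^1$, of rank $\rho>m$, whose total Chern class is $1$ plus a non-zero multiple of $zh$.

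Let $Y=\p(\mathcal{E})$, let $\xi$ be its relatively ample tautological class, and let $f:Y\to\p^1$ be the projection. After rescaling $z$ we have
$$\xi^\rho=zh\,\xi^{\rho-m-1}.$$
Put $\lambda=\int_XL^{2m}>0$ and $\sigma=\int_Xz^2$. Since $Lz=0$, the only monomials in $L,z,\xi$ that are not killed by $f_*$ are the following three:
\begin{equation}\label{epush}
f_*(L^{2m}\xi^{\rho-1})=\lambda,\qquad f_*(z^2\xi^{\rho-1})=\sigma,\qquad f_*(z\xi^{\rho+m})=\sigma h.
\end{equation}
Let $N^+$ be the $\q$-span of the $L^i\xi^j$ for $i\le 2m$, $j<\rho$. Let $N$ be the span of $N^+$ and of the $z\xi^j$, $j<\rho$. Then $M=N+hN$ is a graded subring of $H^*(Y)$. It is free over $R=\q[h]/(h^2)$, and the pairing $f_*(vv')\in R$ on it is perfect; this is seen from (\ref{epush}) modulo $h$.

Choose a rational $\varepsilon>0$ such that $L+h+\varepsilon\xi$ is ample, and put $a=L+\varepsilon\xi$. Define symmetric $\q$-bilinear forms $P$ and $C$ on $N$ by
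$$f_*(vv'e^a)=P(v,v')+hC(v,v').$$
By (\ref{epush}) we have $P(N^+,z)=0$, $C(N^+,N^+)=0$, and $C(z,z)=0$. Besides, $P(z,z)$ is a positive multiple of $\sigma$.

{\bf An imaginary eigenvalue.} On $N^+$ the form $P$ is a tensor product of two Hankel forms:
$$P(L^i\xi^j,L^{i'}\xi^{j'})=\frac{\lambda}{(2m-i-i')!}\cdot\frac{\varepsilon^{\rho-1-j-j'}}{(\rho-1-j-j')!},$$
where $1/n!=0$ for $n<0$. For $0\le k\le n+1$ the Vandermonde formula gives
$$\Delta(n,k):=\det\Big(\frac1{(n-i-j)!}\Big)_{0\le i,j<k}=(-1)^{k(k-1)/2}\prod_{i=0}^{k-1}\frac{i!}{(n-i)!}.$$
Hence the two Hankel forms have monic orthogonal polynomials $p_i(L)$ and $q_j(\xi)$ for $i,j\le m$, and their squares have the signs $(-1)^i$ and $(-1)^j$. Moreover, $p_m(0)=\pm\Delta(2m-1,m)/\Delta(2m,m)\neq0$.

Let $V^+$ be the span of the $p_i(L)q_j(\xi)$ with $i+j=m$, and let $V=V^+\oplus\q z$. Then $V$ is the $P$-orthogonal complement to $N_{<m}$ in $N_{\le m}$, where the subscripts refer to degrees. The form $P$ is non-degenerate on $N_{<m}$, and $(-1)^mP$ is positive definite on $V^+$. We have
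$$C(p_m(L),z)=p_m(0)\,\sigma\,\varepsilon^{\rho+m}/(\rho+m)!\neq0.$$
So there is a non-zero $y\in V^+$ such that $P(y,-)=C(z,-)$ on $V^+$. The operator $P^{-1}C$ on $V$ sends $z$ to $y$, and sends $y$ to $\frac{P(y,y)}{P(z,z)}z$. By our assumption this coefficient is a negative rational number. Let $\mu\in\qlb$ be its square root, and put $v_0=y+\mu z$. Then
\begin{equation}\label{eeig}
C(v_0,v)=\mu P(v_0,v)\quad\text{for all }v\in V.
\end{equation}

{\bf An exterior power.} Let $e_1,\dots,e_s$ be a homogeneous basis of $N_{<m}$. Let $Y_1$ be the fibre product of $s+1$ copies of $Y$ over $\p^1$; it is smooth and connected. Antisymmetrization of exterior products gives a map $\Lambda^{s+1}_RM\to H^*(Y_1)$. The direct image on $\p^1$ of $(w_0\wedge\dots\wedge w_s)\cdot(w'_0\wedge\dots\wedge w'_s)$ equals $(s+1)!\det(f_*(w_iw'_j))$. Hence our map is injective, and the Poincar\'e pairing on its image $M_1$ is $\q$-valued and non-degenerate. In particular, $M_1\otimes\qlb$ embeds into $H^*(Y_1)$.

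The lowest degree part of $M_1$ consists of the classes
$$u_v=e_1\wedge\dots\wedge e_s\wedge v,\qquad v\in V.$$
Let $g$ be their degree, and put $r=\dim Y_1-2g$. The highest degree part of $M_1$ is dual to the lowest one, and has degree $g+r$.

Let $a_1$ be the sum of the pull-backs of $a$ from all the factors. Then $M_1$ is stable under multiplication by $a_1$ and $h$. For $v,v'\in V$, the direct image of $u_vu_{v'}e^{a_1}$ on $\p^1$ is $(s+1)!$ times the Gram determinant of $(e_1,\dots,e_s,v)$ against $(e_1,\dots,e_s,v')$ for the form $P+hC$. The two off-diagonal blocks of this Gram matrix are divisible by $h$. Hence the determinant is a fixed non-zero rational multiple of $P(v,v')+hC(v,v')$. Multiplying by $e^{\beta h}$ and integrating, we obtain
$$\int_{Y_1}u_vu_{v'}(a_1+\beta h)^r=c\,\big(\beta P(v,v')+C(v,v')\big)$$
for all $\beta$, with a constant $c\neq0$. In particular, $r\ge1$. Differentiating with respect to $\beta$ we get
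$$r\int_{Y_1}u_vu_{v'}(a_1+\beta h)^{r-1}h=c\,P(v,v').$$

Now take $\beta=s+1$. Then $A=a_1+\beta h$ and $B=A+h$ are ample. Put $u=u_{v_0}\neq0$. By (\ref{eeig}), the class $A^ru-r(\beta+\mu)A^{r-1}hu$ is orthogonal to all the $u_v$. It lies in the highest degree part of $M_1\otimes\qlb$, and so it is zero. Thus
$$A^{r-1}(B-xA)u=0\quad\text{for}\quad x=1+\frac1{r(\beta+\mu)}\in\q(\mu)\setminus\q.$$
Besides, $A^{r+1}u=0$ for degree reasons.

{\bf Conclusion.} Cut $Y_1$ by $r-1$ general divisors whose classes are multiples of $A$. We obtain a smooth connected $Y_2$ of dimension $2g+1$. The restriction $u'\in H^{2g}(Y_2)$ of $u$ is non-zero. The Gysin map is injective above the middle dimension; hence $Bu'=xAu'$ and $A^2u'=0$. This contradicts Lemma \ref{leig}.
\end{proof}

\begin{coro}\label{chodge}
Let $X$ be connected of dimension $D$, with an ample class $L$. Suppose that homological and numerical equivalence coincide on $X$. Then for $2j\le D$ the map $L^{D-2j}:A^j(X)\to A^{D-j}(X)$ is bijective, and the form $(-1)^j\int_XL^{D-2j}z^2$ is positive definite on $A^j(X)\cap\ke L^{D-2j+1}$.
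\end{coro}
\begin{proof}
The map is injective by hard Lefschetz, and its source and target are dual finite-dimensional spaces. So $A^*(X)$ has a Lefschetz decomposition, and our form is non-degenerate. For $j=0$ it is positive. For $j>0$ restrict $z$ to a smooth complete intersection of dimension $2j$, cut out by multiples of $L$. There $Lz$ vanishes, since its Gysin image does. By Theorem \ref{tind} the form is semidefinite, and hence it is definite.
\end{proof}

\section{Motives over fields and over discrete valuation rings}\label{sfield}

In \S\ref{smot} we list the properties of motives that we use. In \S\ref{salg} we prove the Main Theorem for varieties over fields. In \S\ref{ssemi} we study semistable schemes, and in \S\ref{strait} we derive a bound for weights over a discrete valuation ring.

\subsection{Conventions on motives}\label{smot}

For a reasonable $S$, $\dmc(S)$ is the category of constructible Beilinson motives \cite{degcis}. For a variety $f:X\to\spe k$ we put $h(X)=f_*\one_X$. We use the following facts.

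(M1) The categories $\dmc(-)$ have the six operations, localization triangles, proper and smooth base change, absolute purity, and duality. They are continuous: objects and morphisms over a localization of $S$ extend to an open neighbourhood of it. See \cite{degcis}.

(M2) $\dmc(S)$ has a bounded weight structure $w=\wchow$ (\cite{hebpo}, \cite{brelmot}). Its heart consists of the {\it Chow motives}, that is, of the retracts of finite sums of objects $f_*\one_X(n)[2n]$ with $f$ proper and $X$ regular. Over a perfect field these are the usual Chow motives. The functors $f^*$ and $f_!$ preserve the classes $w\le0$, whereas $f^!$ and $f_*$ preserve the classes $w\ge0$; duality exchanges these classes. Pull-backs along smooth morphisms, localizations, and field extensions preserve both classes. If $i$ and $j$ are complementary closed and open immersions, then $M$ has $w\le0$ if and only if $i^*M$ and $j^*M$ do.

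(M3) If $l$ is invertible on $S$, there is a realization $R_l:\dmc(S)\to D^b_c(S,\ql)$ that commutes with the six operations (\cite{cdet}, \S7.2).

We endow $D^b_c(S,\ql)$ with the middle perverse $t$-structure (\cite{bbd}, \cite{gab}). Over a field it has the usual normalization. Over a Dedekind scheme we give the closed points of the base dimension $0$, and its generic point dimension $1$. Thus an object of degree $c+1$ restricts to an object of degree $c$ on the generic fibre. This $t$-structure is self-dual up to a shift. Its heart has finite length, by the argument of Th\'eor\`eme 4.3.1 of \cite{bbd} and absolute purity.

\begin{defi}
We say that the ($l$-adic) {\it motivic $t$-structure exists} on $\dmc(S)$ if the preimages under $R_l$ of the two halves of the perverse $t$-structure form a $t$-structure.
\end{defi}

In this case the $t$-structure is bounded, $R_l$ is conservative, and objects of the heart have finite length. Over a field the definition agrees with that of \cite{beilr}; see \S1.3 of ibid. The hypothesis of the Main Theorem is the following one.

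{\bf (H)} For every algebraically closed $k$ there is a prime $l\neq\cha k$ such that the $l$-adic motivic $t$-structure exists on $\dmc(k)$.

We will use two results of Bondarko.

\begin{theo}[\cite{bmm}, \S3]\label{tbmm}
Suppose that for every algebraically closed $k$ the $l$-adic motivic $t$-structure on $\dmc(k)$ exists for all $l\neq\cha k$, and does not depend on $l$.

1. For any reasonable $S$ there is a bounded $t$-structure on $\dmc(S)$ that restricts to the $l$-adic motivic $t$-structure over $S[1/l]$, for each $l$. We call it motivic also. It is obtained by gluing from any closed subscheme and its complement.

2. Suppose moreover that the $t$-structures over algebraically closed fields are transversal to $\wchow$. Then the same holds over any $S$ that is separated and of finite type over a field.
\end{theo}

\subsection{The case of equal characteristic}\label{salg}

\begin{theo}\label{tfield}
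Let $k$ be algebraically closed. Suppose that the $l$-adic motivic $t$-structure $t$ exists on $\dmc(k)$.

1. $t$ is transversal to $\wchow$.

2. Homological and numerical equivalence coincide for smooth projective $k$-varieties, and the standard conjecture of Hodge type holds for them.

3. $t$ is also the $l'$-adic motivic $t$-structure for any prime $l'\neq\cha k$.
\end{theo}
\begin{proof}
1. The heart $\hrt$ is stable under tensor products and duals, since this can be checked after applying $R_l$. It is Tannakian with the fibre functor $R_l$.

We recall an argument from \S1.4 of \cite{beilr}. Let $X$ be smooth projective of pure dimension $D$, and put $h^a(X)=H^a(h(X))$. An ample class induces morphisms $h^{D-a}(X)\to h^{D+a}(X)(a)$. They are isomorphisms, because their realizations are. By Deligne's splitting criterion we get $h(X)\cong\bigoplus_ah^a(X)[-a]$.

Hence $h^a(X)$ is pure of weight $a$. Passing to twists and retracts, we see that $H^a(M)$ is pure of weight $a$ for every Chow motive $M$. So Theorem \ref{ttann} applies.

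2. A cycle of codimension $j$ on $X$ is a morphism $\one\to h(X)(j)[2j]$. Its cohomology class is the realization of the component $\one\to h^{2j}(X)(j)$. If this class is non-zero, the component splits by Theorem \ref{ttann}(1). A retraction gives a cycle whose intersection number with the given one is $1$. The second statement now follows from Corollary \ref{chodge}.

3. Recall that the Betti numbers $b_a$ of a smooth projective $X$ do not depend on the prime; this follows from the Weil conjectures by specialization. We show by induction on $D=\dim X$ that $R_{l'}h^a(X)$ lies in degree $0$.

For $a<D$ the object $h^a(X)$ embeds into $h^a$ of a smooth hyperplane section. The embedding splits by assertion 1, so the inductive assumption applies. For $a>D$ we use the hard Lefschetz isomorphisms above. The categorical dimension of $h^a(X)$ equals $b_a$. Hence for $a\neq D$ the summand $h^a(X)[-a]$ accounts for all of the $l'$-adic cohomology of $X$ in degree $a$. So the realization of the remaining summand $h^D(X)[-D]$ lies in degree $D$.

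Every simple object of $\hrt$ is a retract of some $h^a(X)(n)$, and has positive dimension. So $R_{l'}$ sends it to a non-zero object of degree $0$. Therefore $R_{l'}$ is $t$-exact and conservative.
\end{proof}

Combining this theorem with Theorem \ref{tbmm}, we obtain the following.

\begin{coro}\label{cequi}
Assume (H). Then the motivic $t$-structure exists over every reasonable $S$. It is transversal to $\wchow$ if $S$ is of finite type over a field.
\end{coro}

\subsection{Semistable schemes: monodromy and invariant cycles}\label{ssemi}

Let $O$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $\kappa$, where $l\neq\cha\kappa$. Let $I$ be the absolute Galois group of $K$. Let $\mathcal{Y}$ be a projective strictly semistable $O$-scheme of relative dimension $n$, with special fibre $Y_0$ and geometric generic fibre $\bar Y$.

Denote by $Y^{(k)}$ the disjoint union of the $(k+1)$-fold intersections of components of $Y_0$; it is smooth of dimension $n-k$. Let $\delta:H^*(Y^{(k)})\to H^*(Y^{(k+1)})$ be the alternating sum of the restrictions. Its transpose $\delta'$ is the alternating sum of the Gysin maps.

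We recall the properties of the weight spectral sequence of Rapoport and Zink (\cite{rz}, \S2; \cite{ill}, \S3; \cite{tsai}, \S2). It converges to $H^*(\bar Y)$. Using formal variables $x,y$ to label the summands, and normalizing signs suitably, we have
\begin{equation}\label{erz}
E_1=\bigoplus_{a,b\ge0}H^*(Y^{(a+b)})(-b)\,x^ay^b,\qquad d_1=\delta x+\delta'y^{-1}.
\end{equation}
The summand indexed by $(a,b)$ lies in the column $a-b$, and $y^{-1}$ kills the summands with $b=0$. The logarithm $N$ of the monodromy acts on the spectral sequence; on $E_1$ it is $xy^{-1}$.

The specialization map $H^*(Y_0)\to H^*(\bar Y)$ is the abutment of a morphism from the Mayer--Vietoris spectral sequence of $Y_0$. On $E_1$ this morphism is the inclusion of the summands with $b=0$, that is, of $\ke N$. Both spectral sequences degenerate at $E_2$. For (\ref{erz}) this is proved in \cite{naka}. For the Mayer--Vietoris one it follows from the Weil conjectures by spreading out.

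\begin{pr}\label{psemi}
Suppose that homological and numerical equivalence coincide for all smooth projective $\kappa$-varieties.

1. For $r\ge0$ the map $N^r$ is an isomorphism from the column $-r$ of $E_2$ onto its column $r$.

2. The map $H^q(Y_0)\to H^q(\bar Y)^I$ is surjective for all $q$.
\end{pr}
\begin{proof}
We first prove assertion 1 together with the following statement.

$(*)$ Any element of $E_2$ killed by $N$ is represented by a cocycle of $E_1$ killed by $N$.

The complex (\ref{erz}) and the operator $N$ are the realizations of a complex of homological $\kappa$-motives and of its endomorphism (up to a twist). By \cite{jan} and our assumption, the category of homological motives is abelian semisimple. So all additive functors on it are exact. The functors $A^*(-\otimes h(W))\otimes\re$, for $W$ smooth, projective and connected, are jointly faithful. Hence it suffices to prove the analogues of assertion 1 and of $(*)$ for the complexes
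$$E=\bigoplus_{a,b\ge0}A^*(Y^{(a+b)}\times W)_\re\,x^ay^b,\qquad d=\delta x+\delta'y^{-1}.$$

Let $L$ be the sum of the pull-backs of ample classes on $\mathcal{Y}$ and $W$. Give the summand $A^j(Y^{(a+b)}\times W)_\re\,x^ay^b$ the bidegree
$$\big(2j-\dim(Y^{(a+b)}\times W),\ a-b\big).$$
By Corollary \ref{chodge}, $L$ and $N$ are the raising operators of an action of $G=SL_2(\re)\times SL_2(\re)$ on $E$, with these weights. The operator $d$ commutes with $L$ and $N$, and has bidegree $(1,1)$.

Define a bilinear form $\psi$ on $E$ by
$$\psi(ux^ay^b,\,vx^by^a)=(-1)^{j+a}\int uv\qquad(u\in A^j),$$
all other pairs of summands being orthogonal. Each of the operators $L$, $N$, $\delta x$, and $\delta'y^{-1}$ raises $j+a$ by one. Since $\delta'$ is the transpose of $\delta$, it follows that $L$, $N$, and $d$ are skew-adjoint for $\psi$. By Corollary \ref{chodge}, the form $\psi(u,L^rN^su')$ is symmetric and positive definite on the lowest weight vectors of bidegree $(-r,-s)$. For such a vector $u$, the Weyl element $\omega\in G$ sends $L^iN^ju$ to a positive multiple of $(-1)^{i+j}L^{r-i}N^{s-j}u$. Therefore $\psi(v,\omega v')$ is a Euclidean inner product on $E$. The adjoint of $d$ for it is $d^*=-\omega^{-1}d\omega$.

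We may assume that $d\neq0$. Then $d$ is a highest weight vector in $\en(E)$. It generates a subrepresentation $U\cong\re^2\boxtimes\re^2$, which contains $d^*$. The anticommutator gives a $G$-equivariant map
$$\operatorname{Sym}^2U=(\operatorname{Sym}^2\re^2\boxtimes\operatorname{Sym}^2\re^2)\oplus\re\to\en(E).$$
This map kills the first summand, because $d^2=0$. So the Laplacian $dd^*+d^*d$ commutes with $G$. Its kernel is thus a subrepresentation of $E$. This kernel consists of cocycles and maps isomorphically onto the cohomology of $E$. Assertion 1 and $(*)$ follow.

Now we prove assertion 2. Let $F^\bullet$ be the filtration of $H^q(\bar Y)$ given by the spectral sequence, and let $v\in F^p$ be killed by $N$. By $(*)$ and the degeneration of both spectral sequences, $v$ is congruent modulo $F^{p+1}$ to the image of a class in $H^q(Y_0)$. That image is killed by $N$ too. By descending induction on $p$, the whole of $\ke N$ comes from $H^q(Y_0)$. It remains to note that $H^q(\bar Y)^I\subset\ke N$.
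\end{proof}

\begin{coro}\label{cwm}
Suppose that the motivic $t$-structure exists on $\dmc(\overline{\mathbb{F}}_p)$. Then for all $l\neq p$ the $l$-adic weight-monodromy conjecture holds for smooth projective varieties over finite extensions of $\q_p$.
\end{coro}
\begin{proof}
By de Jong's theorem (\cite{dj}, Theorem 6.5), after a finite extension of the base field the cohomology of such a (geometrically connected) variety is a direct summand of that of a variety with a projective strictly semistable model. For the latter the filtration given by (\ref{erz}) is the filtration by Frobenius weights. So it remains to apply Theorem \ref{tfield}(2,3) and Proposition \ref{psemi}(1).
\end{proof}

\subsection{A bound for weights over a discrete valuation ring}\label{strait}

Let $O$ be any excellent discrete valuation ring, with fraction field $K$ and residue field $\kappa$. We denote by $j$ and $i$ the inclusions of the generic and of the special fibre into any $O$-scheme, and we fix $l\neq\cha\kappa$.

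\begin{pr}\label{ptrait}
Assume (H). Let $P$ be a Chow motive over $K$ that lies in degree $c$. Then $H^a(i^*j_*P)=0$ for $a<c$, and the simple subquotients of $H^c(i^*j_*P)$ have weights at most $c$.
\end{pr}
\begin{proof}
Write $R_lP=V[-c]$, and let $I$ be the inertia group. The realization of $i^*j_*P$ is $R\Gamma(I,V)[-c]$. This gives the first statement, and shows that $H^c(i^*j_*P)$ realizes to $V^I$.

We may replace $O$ by any excellent discrete valuation ring dominating it. Indeed, the base change morphism for $H^c(i^*j_*P)$ is a monomorphism, since it realizes to an inclusion of spaces of invariants. Besides, extension of the residue field is $t$-exact and conservative, and preserves pure objects and their weights.

So we may assume that $O$ is complete and $\kappa$ is algebraically closed. Twisting by $(n)[2n]$ does not affect the statement. Hence, after a finite extension, we may assume that $P$ is a retract of $h(Y)$ for a smooth projective geometrically connected $Y$. If $Y'\to Y$ is an alteration of smooth projective varieties, then $h(Y)$ is a retract of $h(Y')$. So, by Theorem 6.5 of \cite{dj}, we may also assume that $Y$ is the generic fibre of a projective strictly semistable $f:\mathcal{Y}\to\spe O$.

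Consider the composition
$$h(Y_0)=i^*f_*\one\to i^*j_*h(Y)\to i^*j_*P.$$
On $H^c$ its realization is $H^c(Y_0)\to H^c(\bar Y)^I\to V^I$ (up to extension of scalars). This map is surjective by Theorem \ref{tfield} and Proposition \ref{psemi}(2). Hence $H^c(i^*j_*P)$ is a quotient of $H^c(h(Y_0))$. Since $Y_0$ is proper, $h(Y_0)$ has $w\le0$. It remains to apply Proposition \ref{pcrit}(II2) over $\kappa$.
\end{proof}

\section{Transversality over a general base}\label{sbase}

Throughout this section we assume (H). In \S\ref{srad} we extend Proposition \ref{ptrait} to all schemes of finite type over $O$. In \S\ref{smain} we deduce that simple motivic sheaves are pure.

\subsection{A Radon transform with a Kummer kernel}\label{srad}

We keep the notation of \S\ref{strait}. Let $X=\af^e\times\p^n$ over $O$. Let $V$ be the affine space of forms of degree $l$ on $\p^n$, and let $d$ be its relative dimension. Put $T=\af^e\times V$, and consider the projections $r:X\times V\to X$ and $q:X\times V\to T$.

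Let $\pi:Z\to X\times V$ be the cyclic cover $y^l=\varphi(x)$. Here $\varphi\in V$, and $y$ lies in the fibre of $\mathcal{O}(1)$ at $x$. It is \'etale outside the universal hypersurface $\mathcal{H}=\{\varphi(x)=0\}$, and it is totally ramified along $\mathcal{H}$. Both $\mathcal{H}$ and $Z$ are smooth over $X$: the first is a vector bundle, and the second is an affine bundle over the total space of $\mathcal{O}(1)$.

In particular $\pi^!\one\cong\one$, so we have a trace morphism $\pi_*\one\to\one$. Its composition with the unit $\one\to\pi_*\one$ is a scalar, which equals $l$ as one sees outside $\mathcal{H}$. Hence $\pi_*\one=\one\oplus\mathcal{K}$. We put
$$\Phi:\dmc(X)\to\dmc(T),\qquad\Phi(M)=q_*(r^*M\otimes\mathcal{K}),$$
and use the same formula for the fibres over $K$ and $\kappa$.

\begin{lem}\label{lrad}
1. $\Phi$ commutes with $i^*$ and $j_*$. It preserves pure objects and their weights.

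2. Over $K$ and over $\kappa$ the functor $\Phi[d]$ is $t$-exact.

3. Let $Q$ be a simple motivic sheaf on $X_\kappa$ whose support has dimension $e$ and dominates $\af^e_\kappa$. Then $\Phi(Q)$ is non-zero at the generic point of $T_\kappa$.
\end{lem}
\begin{proof}
1. By the projection formula, $\Phi$ is a natural direct summand of $(q\pi)_*(r\pi)^*$. Here $r\pi$ is smooth and $q\pi$ is proper. So the statement follows from (M1) and (M2).

2. It suffices to check this for $l$-adic complexes $M$. Let $\iota$ be the inclusion of $\mathcal{H}$, and let $u$ be that of its complement. We have $\iota^*\mathcal{K}=0$, since $\pi$ is totally ramified along $\mathcal{H}$.

The reduced preimage of $\mathcal{H}$ in $Z$ is a divisor that is isomorphic to $\mathcal{H}$, and so is smooth over $X$. By relative purity, both $\iota^!r^*M$ and $\iota^!\pi_*\pi^*r^*M$ are isomorphic to $\iota^*r^*M(-1)[-2]$. The second complex is the direct sum of the first one and of $\iota^!(r^*M\otimes\mathcal{K})$. Comparing the dimensions of stalks, we get $\iota^!(r^*M\otimes\mathcal{K})=0$.

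Thus $\Phi(M)\cong(qu)_!M'\cong(qu)_*M'$, where $M'$ is the tensor product of $u^*r^*M$ with a local system. The functor $M\mapsto M'[d]$ is $t$-exact, and the morphism $qu$ is affine. So the assertion follows from Artin's vanishing theorem (\cite{bbd}, 4.1.1--4.1.2).

3. The fibre of the support of $Q$ over the generic point of $\af^e_\kappa$ consists of the generic point of this support. The generic form $\varphi$ does not vanish there. By proper base change, the geometric generic stalk of $R_l\Phi(Q)$ is a non-empty sum of generic stalks of $R_lQ$, tensored with spaces of dimension $l-1$.
\end{proof}

\begin{pr}\label{pkey}
Let $X$ be separated and of finite type over $O$. Let $P$ be a Chow motive over $X_K$ such that $P[c]$ is a simple motivic sheaf. Then for $a\le c$ the simple subquotients of $H^a(i^*j_*P)$ have weights at most $a$.
\end{pr}
\begin{proof}
By Corollary \ref{cequi}, simple motivic sheaves on varieties over $K$ and $\kappa$ are pure. Suppose that $Q$ is a simple subquotient of $H^a(i^*j_*P)$ of weight $m>a$, where $a\le c$. Its support is irreducible; let $e$ be the dimension of this support.

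First we reduce to the setting of Lemma \ref{lrad}. Replace $X$ by an affine open subscheme meeting the support of $Q$, and push forward along a closed embedding into an affine space. Some $e$ of the coordinates are algebraically independent on the support of $Q$. Compactifying in the remaining directions, we get an open embedding into $\af^e\times\p^n$. Replace $P$ by its intermediate extension on the generic fibre. This is again a shift of a simple object, so it is pure. Its weight is $0$, as one sees on the open part. Lastly, replace $Q$ by a simple subquotient of the new $H^a(i^*j_*P)$ that restricts to it. So we may assume that $X=\af^e\times\p^n$, and that $Q$ is as in Lemma \ref{lrad}(3).

By Lemma \ref{lrad}, $\Phi(P)$ is a Chow motive on $T_K$ that lies in degree $c+d$. Besides, $\Phi(Q)[d]$ is a subquotient of $H^{a+d}(i^*j_*\Phi(P))$. It is pure of weight $m+d$, and it is non-zero at the generic point $\eta$ of $T_\kappa$.

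The local ring $O'$ of $T$ at $\eta$ is an excellent discrete valuation ring. Its fraction field is the function field of $T_K$. The fibres of $T$ have dimension $d+e$, so restriction to their generic points lowers degrees by $d+e$. Hence $\Phi(P)$ restricts to a Chow motive $P'$ of degree $c-e$ over the fraction field of $O'$. Moreover, $H^{a-e}(i^*j_*P')$ has a non-zero subquotient that is pure of weight $m-e>a-e$. Since $a-e\le c-e$, this contradicts Proposition \ref{ptrait} for $O'$.
\end{proof}

\subsection{The main theorem and its consequences}\label{smain}

\begin{theo}\label{tmain}
Assume (H), and let $S$ be reasonable. Then the motivic $t$-structure on $\dmc(S)$ is transversal to $\wchow$.
\end{theo}
\begin{proof}
By Corollary \ref{cequi} we may assume that $S$ is of finite type over a Dedekind scheme $B$ with function field $K$. Objects of the heart have finite length, since this holds over $S[1/2]$ and $S[1/3]$. By Proposition \ref{pcrit}(II1) we should prove that any simple object $M$ is pure. The restriction of $M$ to an open subscheme is simple or zero.

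Suppose that $M_K=0$. By continuity $M$ is supported on finitely many closed fibres, and hence on a single one. So it is pure by Corollary \ref{cequi}.

Now let $M_K\neq0$. Then $M_K$ is a shift of a simple object. Indeed, take a simple quotient of $M_K[-1]$. By continuity the projection extends to a morphism of motivic sheaves over $S_U$, for some non-empty open $U\subset B$. This extension is a monomorphism, because $M|_{S_U}$ is simple. Hence the projection is an isomorphism.

Thus $M_K$ is pure by Corollary \ref{cequi}. Shift $M$ so that $M_K$ becomes a Chow motive; let $c+1$ be the degree in which $M$ now lies. It suffices to prove that $M$ has $w\le0$. Indeed, the dual of $M$ is also a shift of a simple object whose generic fibre is a non-zero Chow motive. Applying the statement to it, we get that $M$ has $w\ge0$.

The motive $M_K$ is a retract of a sum of objects $f_*\one_Y(n)[2n]$, with $Y$ regular and proper over $S_K$. These data extend over a non-empty open $U\subset B$. The regular locus of an excellent scheme is open, so after shrinking $U$ the extensions of the schemes $Y$ are regular. Hence $M|_{S_U}$ is a Chow motive.

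By (M2) it remains to check that $i^*M$ has $w\le0$, where $i$ is the inclusion of the fibre over one of the finitely many points of $B\setminus U$. Since $M[c+1]$ has no non-zero subobjects or quotients supported on this fibre, we have
$$H^a(i^*M)=0\ \text{ for }a>c,\qquad H^a(i^!M)=0\ \text{ for }a\le c+1.$$
Localize $B$ at our point. The distinguished triangle $i^!M\to i^*M\to i^*j_*M_K$ gives $H^a(i^*M)\cong H^a(i^*j_*M_K)$ for $a\le c$. The motive $M_K$ lies in degree $c$. So, by Proposition \ref{pkey}, for every $a$ the simple subquotients of $H^a(i^*M)$ have weights at most $a$. By Proposition \ref{pcrit}(II2) for the fibre, $i^*M$ has $w\le0$.
\end{proof}

\begin{coro}\label{cmain}
Assume (H), and let $S$ be reasonable.

1. Every motivic sheaf on $S$ has a functorial finite weight filtration with pure semisimple factors. Morphisms are strictly compatible with these filtrations.

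2. If $X$ is regular and $f:X\to S$ is proper, then $f_*\one_X$ is a direct sum of shifts of simple motivic sheaves.

3. If $l$ is invertible on $S$, then the Chow-weight spectral sequence for the functor ${}^pH^0\circ R_l$ degenerates at $E_2$ for every object of $\dmc(S)$.
\end{coro}
\begin{proof}
Combine Theorem \ref{tmain} with Proposition \ref{pcrit}(II2) and with Theorem 1.2.1, Proposition 1.2.4(II), and Proposition 3.2.1(II, III1) of \cite{btrans}.
\end{proof}

\begin{rema}
1. The weight-monodromy conjecture cannot be bypassed here. Let $S$ be the spectrum of the ring of integers of a $p$-adic field, and let $Y$ be smooth projective over this field. The purity of the intermediate extension of $h^q(Y)$ bounds the Frobenius weights of $H^q(\bar Y)^I$ by $q$. Together with the dual bound, this is the weight-monodromy conjecture for $H^q(\bar Y)$.

2. Theorem \ref{tind} says nothing about the vanishing of a primitive algebraic class of square zero. So it does not prove the standard conjecture of Hodge type by itself. Such classes are excluded by Theorem \ref{ttann}, and this requires the $t$-structure.

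3. The proof of Proposition \ref{pkey} uses a projection onto an affine space over $O$. For this reason we do not treat general excellent base schemes, such as $\spe\z_p[[x,y]]$.
\end{rema}

\end{document}
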